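\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\Declare​MathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Nearly Linear Time Posterior Sampling\\ for Generalised Linear Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

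\begin{document}
\maketitle

\begin{abstract}
Minibatch samplers aim to draw from a posterior in few passes over the data. In the known guarantees the number of passes grows polynomially with the condition number or with the dimension. We show that for log-concave generalised linear models, with $N$ terms and $d$ parameters, polylogarithmically many passes per sample suffice. After a warm-up of $\Ot(Nd^{5/2})$ arithmetic operations from a cold start, each effectively independent sample costs $\Ot(Nd)$ operations, the price of one gradient evaluation. Neither smoothness nor strong convexity is assumed, and the accuracy and all scale parameters enter only through logarithms. We obtain: a) these bounds for Bayesian logistic regression with arbitrary design; b) the same bounds for the uniform distribution on a polytope with $N$ facets; and c) the model evidence, or the volume of the polytope, to relative error $\epsilon$ in $\Ot(Nd^{5/2}+Nd^2/\epsilon^2)$ operations. The sampler gives each observation a slack variable and revisits it only when the slack might have run out.
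\end{abstract}

\section{Introduction}
In Bayesian learning one must sample from a distribution $\pi_*\propto\exp(-F)$ on $\R^d$, where $F$ is a sum of $N$ terms, one for each observation. Evaluating $\nabla F$ takes a pass over the data, or \emph{epoch}, and standard samplers need many gradients per sample. Stochastic gradient Langevin dynamics (SGLD) \cite{WT} reads only a batch of the data at each step, at the price of a bias. Shaw and Whalley \cite{SW} showed that the order in which the data are read matters: Random Reshuffling, which visits each observation once per epoch, reduces this bias, both in their bounds and in their experiments on logistic regression. The bias of ordinary SGLD has since been shown to be of first order in the step size \cite{PW}. Behind these results lies a more basic question. How many epochs does a posterior sample need, if the sampler is free to choose when to visit each observation?

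The known answers depend on the condition number $\kappa$ of $F$. For sums of smooth terms, $\Ot(N+\kappa\sqrt{Nd})$ gradients of single terms give a sample of high accuracy \cite{CCDR}, improving on \cite{LST}. With full gradients, $\Ot(\kappa^{2/3}d^{1/3})$ epochs suffice \cite{CCRZ}. The dependence on $\kappa$ has been reduced to $\sqrt\kappa$ from a warm start \cite{CCLZ}, and the dependence on $d$ is subpolynomial when $\kappa\le2$ \cite{OAI}. However, $\kappa$ can be very large for regression models, and a linear change of variables need not help. For example, with separable data and a diffuse prior, the posterior of a logistic regression is close to a Gaussian restricted to a polyhedral cone, with very steep walls.

Samplers designed for convex bodies do not depend on $\kappa$, but they are slow in $d$. Consider the limiting case of a polytope with $N$ facets. Even in isotropic position and from a warm start, the best bound known to us is $\Ot(Nd^2)$ operations per sample, the cost of $d$ epochs. It follows from the ball walk of \cite{MV} and the isoperimetric bound of \cite{Kl}. The bounds known to us for computing the volume exceed $Nd^3$ \cite{JLLV,LV18}.

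In this work we consider potentials in which each term is a convex function of one linear form. This class contains logistic and quantile regression, the Bayesian lasso and, up to a negligible error, Gaussian priors and linear constraints. We prove the following.
\begin{itemize}
\item After a warm-up of $\Ot(Nd^{5/2})$ operations, each effectively independent sample costs $\Ot(Nd)$ operations, and each observation is visited polylogarithmically often per sample (Section~\ref{sec:conv}). There is no polynomial dependence on $\kappa$ or on the accuracy.
\item For polytopes this saves a factor $d$ per sample over the bound above, and gives the volume in $\Ot(Nd^{5/2}+Nd^2/\epsilon^2)$ operations (Section~\ref{sec:model}).
\item For logistic regression the bounds hold for every design matrix, with logarithmic dependence on its scale and on that of the prior (Section~\ref{sec:logistic}).
\end{itemize}

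Several ingredients come from earlier work. One auxiliary variable per factor is used in slice sampling \cite{DWW}, and epigraph lifts are used in \cite{SWW}. Billiard samplers appear in \cite{GP,PP14} and are used in practical volume computation \cite{CEF}. The fast relaxation of kinetic dynamics in convex potentials was discovered in \cite{CLW} and developed in \cite{LW,EL,FLL}, and for reflecting walls in \cite{EL2,DFZ}. Our Proposition~\ref{prop:gap} is a version of it, proved here for the exact setting we need. Postponing the checks of distant constraints is the idea of \cite{MV}. Velocities built from an ensemble go back to \cite{GW,LMW}, and the cooling schedule to \cite{LV06}. What is new is the complexity bound and the two estimates behind it. First, the covariance of the lifted measure, although of order $N$, can be learned and applied at the cost of a problem of dimension $\Ot(d)$ (Proposition~\ref{prop:ens}). Second, with this preconditioner every observation needs only polylogarithmically many visits per relaxation time, however steep its loss (Proposition~\ref{prop:cost}).

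\section{Preliminaries}\label{sec:prelim}
We consider $\pi_*\propto\exp(-F)$, where
\begin{equation}\label{eq:F}
F(x)=\sum_{i=1}^N\phi_i(\ip{a_i}{x}),\qquad a_i\in\R^d\setminus\{0\},
\end{equation}
and the $\phi_i:\R\to\R$ are convex. Terms of the prior are counted among the $N$ terms. We work in the real-number model. Arithmetic operations, comparisons, rounding, square roots, exponentials, logarithms, uniform and Gaussian random numbers, and evaluations of the $\phi_i$ have unit cost.

The sampler first replaces $F$ by a piecewise linear approximation with $n=N+d$ terms. Its kinks lie on a fine grid $\eta\mathbb Z$, and its affine pieces are computed only when needed (Lemma~\ref{lem:reduce}). In the rest of this section $F=\sum_{i\le n}\phi_i(\ip{a_i}{\cdot})$ denotes this approximation. For $0<\beta\le1$ we write
\[
\pi_\beta=Z(\beta)^{-1}e^{-\beta F}.
\]

\paragraph{The lifted measure.} Give each term a variable $t_i$, write $z=(x,t)\in\R^{d+n}$, and define
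\[
K=\{z:\ t_i\ge\phi_i(\ip{a_i}{x})\text{ for all }i\},\qquad \mu_\beta(dz)\propto e^{-\beta\sum_it_i}\,1_K(z)\,dz .
\]
The set $K$ is a convex polyhedron and $\mu_\beta$ is log-concave. Under $\mu_\beta$ we have $x\sim\pi_\beta$, and the \emph{slacks} $s_i=t_i-\phi_i(\ip{a_i}{x})$ are independent exponential variables of rate $\beta$, independent of $x$. Hence the covariance of $\mu_\beta$ is
\begin{equation}\label{eq:C}
C_\beta=\Cov_{\pi_\beta}(H)+\beta^{-2}D,\qquad H(x)=\bigl(x,(\phi_i(\ip{a_i}{x}))_{i\le n}\bigr),\qquad D=\begin{pmatrix}0&0\\0&I_n\end{pmatrix}.
\end{equation}
The $i$-th constraint involves only the two numbers $B_iz=(\ip{a_i}{x},t_i)$. It says that $B_iz$ lies in the epigraph $E_i\subset\R^2$ of $\phi_i$.

\paragraph{The dynamics.} Let $\Gamma$ be positive definite and let $\mathbf 1=(0,\dots,0,1,\dots,1)$ indicate the $t$-coordinates. Inside $K$ the particle follows the parabola $\ddot z=-\beta\Gamma\mathbf 1$. On hitting a facet with normal $\nu$, its velocity is reflected:
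\[
v\gets v-2\,\frac{\ip{\nu}{v}}{\ip{\nu}{\Gamma\nu}}\,\Gamma\nu .
\]
This flow preserves $\mu_\beta\otimes\mathcal N(0,\Gamma)$. We define a Markov kernel $P$ on $\R^d$ as follows. Given $x$, draw fresh slacks, a velocity $v\sim\mathcal N(0,\Gamma)$ and a time $T\sim\mathrm{Exp}(1)$, run the flow for time $T$, and return the new $x$. Then $P$ preserves $\pi_\beta$ exactly.

\paragraph{The preconditioner.} From points $X_1,\dots,X_{2m}$ at a nearby parameter $\tilde\beta$ we form
\begin{equation}\label{eq:Gamma}
\Gamma=\frac1m\sum_{j=1}^m\Delta_j\Delta_j^\top+\tilde\beta^{-2}D,\qquad \Delta_j=H(X_{2j-1})-H(X_{2j}).
\end{equation}
This matrix is never stored. We write $\Gamma=\Sigma\Sigma^\top$, where the columns of $\Sigma$ are the $m$ vectors $\Delta_j/\sqrt m$ and the $n$ vectors $e_{t_i}/\tilde\beta$. We represent the trajectory as $z(\tau)=z(0)+\Sigma y(\tau)$. Then $\dot y(0)\sim\mathcal N(0,I_{m+n})$, $\ddot y=-\beta\Sigma^\top\mathbf 1$, and a collision is the Euclidean reflection of $\dot y$ along $\Sigma^\top\nu$.

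The matrix $B_i\Sigma$ has at most $m+1$ nonzero columns. All the matrices $B_i\Sigma$ and $G_i=B_i\Gamma B_i^\top$ can be computed in $\mathcal O(nmd)$ operations. After that, evaluating $B_iz(\tau)$ or carrying out a reflection costs $\mathcal O(m)$ operations, since each coordinate of $y$ is stored as a parabola and is altered only by reflections that involve it.

\subsection{Visiting Strategy}
Testing all $n$ constraints after each collision would be too expensive. Instead, each term is left alone for a time proportional to its distance from collision. Fix a speed bound $\Lambda$ and a small negative power of two $r_0$.

\begin{algorithm}[H]
\caption{One step of $P$}\label{alg:step}
\begin{algorithmic}[1]
\State Draw the slacks, $\dot y(0)$ and $T$. Schedule a visit to every term at time $0$.
\While{the next event in the queue occurs before $T$}
\If{it is a visit to term $i$}
\State Discard any collision predicted for $i$.
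\State Find the largest $r\in\{r_0,2r_0,4r_0,\dots,1\}$ for which all four points
\Statex \hspace{5em}$B_iz+rG_i^{1/2}(\pm1,\pm1)^\top$ lie in $E_i$.
\State If $r$ exists, mark $i$ \emph{far} and visit it again after time $r/(2\Lambda)$.
\State Otherwise mark $i$ \emph{near}, predict its collision, and visit it again after $r_0/(2\Lambda)$.
\Else\ (it is a predicted collision)
\State Reflect the velocity and redo the predictions of all near terms.
\EndIf
\EndWhile
\State \Return $x(T)$
\end{algorithmic}
\end{algorithm}

A prediction uses the affine pieces of $\phi_i$ on the grid cell containing $\ip{a_i}{x}$ and on its two neighbours. It is the first time at which the current parabola crosses one of these three lines, and is found by solving quadratic equations.

The warm-up raises $\beta$ from a small value $\beta_0$ to $1$. It uses two groups $\mathcal A,\mathcal B$ of $2m$ particles, which precondition each other, and some \emph{passive} particles, which are never used for preconditioning.

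\begin{algorithm}[H]
\caption{Warm-up}\label{alg:warm}
\begin{algorithmic}[1]
\State Draw all particles independently from the product distribution of Lemma~\ref{lem:reduce}.
\For{$j=0,1,\dots$ while $\beta_j<1$}
\State $\beta_{j+1}\gets\min\{1,(1+\alpha)\beta_j\}$.
\State Build $\Gamma$ from $\mathcal B$ with $\tilde\beta=\beta_j$.
\State Apply $k$ steps at $\beta_{j+1}$ to each particle of $\mathcal A$ and to each passive particle.
\State Build $\Gamma$ from $\mathcal A$ with $\tilde\beta=\beta_{j+1}$. Apply $k$ steps at $\beta_{j+1}$ to each particle of $\mathcal B$.
\EndFor
\end{algorithmic}
\end{algorithm}

\section{Convergence guarantees}\label{sec:conv}
\subsection{Assumptions}
\begin{assumption}\label{ass}
The potential has the form \eqref{eq:F}. For a known $\Theta\ge2$, each $\phi_i$ is convex and $\Theta$-Lipschitz, $|a_i|\le\Theta$, and
\[
F(x)\ge F(0)+|x|/\Theta-\Theta\qquad\text{for all }x\in\R^d .
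\]
\end{assumption}
The last condition forces $N\ge d$. The constant $\Theta$ only fixes the largest and smallest scales in the problem, and it enters the bounds through its logarithm.

\subsection{Sampling and integration}
\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold, let $0<\epsilon<1$ and $M\in\mathbb N$, and let $\Ot$ hide a fixed power of $\log(N\Theta M/\epsilon)$. The following can be done from a cold start, with the stated expected numbers of operations.
\begin{enumerate}
\item[(a)] In $\Ot(Nd^{5/2}+MNd)$ operations, produce $M$ points which, with probability at least $1-\epsilon$, coincide with random variables $X_1,\dots,X_M$ such that $X_j\sim\pi_*$ and
\begin{equation}\label{eq:corr}
|\Cov(f(X_j),g(X_l))|\le\epsilon^{|j-l|}\sqrt{\Var_{\pi_*}f\,\Var_{\pi_*}g}\qquad\text{for all }f,g\in L^2(\pi_*).
\end{equation}
\item[(b)] In $\Ot(Nd^{5/2}+MNd^{3/2})$ operations, produce $M$ points whose joint law is within $\epsilon$ of $\pi_*^{\otimes M}$ in total variation.
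\item[(c)] In $\Ot(Nd^{5/2}+Nd^2/\epsilon^2)$ operations, estimate $\int e^{-F}$ within a factor $1\pm\epsilon$, with probability at least $3/4$.
\end{enumerate}
\end{theorem}
\begin{proof}See Appendix~\ref{sec:proofs}.\end{proof}

\begin{remark}
By \eqref{eq:corr}, the variance of $M^{-1}\sum_jf(X_j)$ is at most $\frac{1+\epsilon}{1-\epsilon}\Var_{\pi_*}(f)/M$ for every observable $f$. This is the sense in which the samples in (a) are effectively independent. It is weaker than the joint independence in (b).
\end{remark}

\begin{remark}
For a dense design, $Nd$ is the size of the input and the cost of one gradient. The guarantee of \cite{SW} for reshuffled SGLD requires a number of steps proportional to $1/\epsilon$ and polynomial in $\kappa$ and $d$, for a more general class of smooth terms. In Theorem~\ref{thm:main} there is no step size, and the only errors come from the approximation of $F$ and from events of very small probability.
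\end{remark}

\section{A Model Problem}\label{sec:model}
The extreme case of a badly conditioned model is a set of hard constraints. Let
\[
\mathcal P=\{x:\ip{a_i}{x}\le b_i,\ i\le N\},\qquad |a_i|=1,
\]
and suppose that $\mathcal P$ lies between the balls of radii $1$ and $R$ about the origin.

\begin{corollary}\label{cor:poly}
The conclusions of Theorem~\ref{thm:main} hold for the uniform distribution on $\mathcal P$ and for $\vol(\mathcal P)$, with $\Ot$ hiding a power of $\log(NRM/\epsilon)$.
\end{corollary}
\begin{proof}
Take $\phi_i(u)=\Theta(u-b_i)_+$ with $\Theta=R+10dM/\epsilon$, and let $\|\cdot\|_{\mathcal P}$ be the gauge of $\mathcal P$. Since $b_i\ge1$, we have $F\ge\Theta(\|x\|_{\mathcal P}-1)_+\ge\Theta(|x|/R-1)$, so Assumption~\ref{ass} holds. Also $F=0$ on $\mathcal P$. With $U\sim\mathrm{Exp}(1)$,
\[
\vol(\mathcal P)\le\int e^{-F}\le\vol(\mathcal P)\,\E(1+U/\Theta)^d\le\frac{\vol(\mathcal P)}{1-d/\Theta}.
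\]
Thus $\pi_*$ is within $\epsilon/(10M)$ of the uniform distribution in total variation. Apply Theorem~\ref{thm:main} with $\epsilon/2$, and change the marginals as in the proof of its part (a).
\end{proof}

\subsection{Discussion}
The cube shows where the gain comes from. A ball walk must take steps small enough to avoid all the walls, and it needs of order $d^2$ of them to cross an isotropic cube. A billiard with standard Gaussian velocity crosses it in time of order one and meets each wall a bounded number of times. The proof shows that this picture is general. Convexity keeps the relaxation time polylogarithmic, although collisions are frequent. Log-concavity of the two-dimensional marginals keeps each individual constraint away from contact for most of the time.

\section{Logistic Regression}\label{sec:logistic}
With features $a_i$, labels $y_i\in\{0,1\}$ and a Gaussian prior of variance $\lambda^2$, the potential is
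\[
F(x)=\frac{|x|^2}{2\lambda^2}+\sum_{i=1}^N\Bigl[\log\bigl(1+e^{\ip{a_i}{x}}\bigr)-y_i\ip{a_i}{x}\Bigr].
\]
This is the model used in the experiments of \cite{SW}. Its condition number can be of order $\lambda^2\sum_i|a_i|^2$.

\begin{corollary}
Let $\Theta_0=\max\{N+d,\max_i|a_i|,\lambda,1/\lambda,M/\epsilon\}$. The conclusions of Theorem~\ref{thm:main} hold for this posterior and its normalising constant, with $N+d$ in place of $N$ and with $\Ot$ hiding a power of $\log\Theta_0$.
\end{corollary}
\begin{proof}
The prior is a sum of $d$ terms $x_j^2/(2\lambda^2)$. Continue each of them linearly outside $|x_j|\le R$, where $R\ge1$, to obtain $F_R\le F$, with equality on $[-R,R]^d$. The losses are nonnegative, so $F_R(x)\ge(|x|-d/2)/\lambda^2$, while $F\le\Theta_0^{\mathcal O(1)}$ on the unit ball. Hence, for $R$ a sufficiently large fixed power of $\Theta_0$, the mass of $e^{-F_R}$ outside the cube is at most $\epsilon/(10M)$ times its mass inside. The potential $F_R$ satisfies Assumption~\ref{ass} with $\Theta=\Theta_0^{\mathcal O(1)}$. Conclude as in Corollary~\ref{cor:poly}.
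\end{proof}

\section{Conclusion}
For log-concave generalised linear models, a suitable schedule for visiting the data brings the cost of a posterior sample down to that of a gradient, up to logarithms, whatever the conditioning. As with Random Reshuffling, every observation is visited regularly. Here the times of the visits are set by the slacks, and the visits introduce no stochastic gradient bias.

The result has limits. It uses the rank-one form of the terms, so it does not settle the complexity of general finite sums, which is posed as an open problem in \cite{CCDR}. It assumes exact real arithmetic, random access to the data and $\Ot(Nd)$ memory. We have not analysed rounding errors or tested the method numerically. Finally, the warm-up estimates the covariance afresh at each of $\Ot(\sqrt d)$ temperatures, and we do not expect its cost $\Ot(Nd^{5/2})$ to be optimal.

\appendix
\section{Proofs}\label{sec:proofs}
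Throughout, $\delta$ is a negative power of two, smaller than $1/(N\Theta^2)$ and than a universal constant, and $\ell=\log(1/\delta)$. The symbol $\lesssim$ hides universal constants. We take
\[
\alpha=\frac1{4\ell\sqrt d},\quad m=\lceil c_2d\ell\rceil,\quad k=\lceil c_3\ell^2\rceil,\quad r_0=\delta^{c_4},\quad\Lambda=c_5\ell,
\]
where $c_1,\dots,c_5$ are sufficiently large universal integers, chosen in this order. Until the proof of Theorem~\ref{thm:main}, $F$ denotes the approximation of Lemma~\ref{lem:reduce} and $\beta\in[\beta_0,1]$. We use the following published facts.
\begin{enumerate}
\item[(F1)] Marginals of log-concave functions are log-concave (Pr\'ekopa). A real log-concave variable $U$ satisfies $\|U-\E U\|_{L^q}\lesssim q\sqrt{\Var U}$ for $q\ge1$ \cite{BGVV}. If also $U\ge0$, then $\Var U\le(\E U)^2$ \cite{BP}.
\item[(F2)] A log-concave density $\rho$ on $\R^p$ with mean $\bar q$ satisfies $\rho(\bar q)\ge e^{-p}\sup\rho$ \cite{Fr}.
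\item[(F3)] A log-concave measure on $\R^p$, $p\ge2$, has Poincar\'e constant $\lesssim\|\Cov\|\log p$ \cite{Kl}.
\item[(F4)] If $M_1,\dots,M_m$ are i.i.d.\ $p\times p$ matrices with $0\preceq M_j\preceq LI$ and $\E M_j\succeq I/2$, then $m^{-1}\sum_jM_j\succeq I/4$ with probability at least $1-pe^{-m/(16L)}$ \cite{Tr}.
\item[(F5)] Consider a billiard in a polyhedron under a constant force, with compact energy sublevel sets. Almost every trajectory has finitely many collisions in bounded time, each transversal and in the relative interior of a facet. The flow preserves energy and phase volume. In a stationary state, the expected number of collisions per unit time in a set of boundary states is the integral over that set of the density times the incoming normal speed \cite{CFS,MPPP}.
\end{enumerate}

\begin{definition}
A matrix $\Gamma$ of the form \eqref{eq:Gamma} is \emph{adapted} to $\beta$ if
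\[
C_\beta\preceq c_1\Gamma\qquad\text{and}\qquad B_i\Gamma B_i^\top\preceq c_1\ell^2\,B_iC_\beta B_i^\top\quad\text{for all }i .
\]
\end{definition}
The first inequality will give fast mixing, and the second will make each step cheap.

\begin{proposition}\label{prop:ens}
Let $X_1,\dots,X_{2m}$ be independent with law $\pi_{\tilde\beta}$. With probability at least $1-\delta$, the matrix \eqref{eq:Gamma} is adapted to every $\beta\in[\tilde\beta,(1+\alpha)\tilde\beta]$.
\end{proposition}
\begin{proof}
Write $C=C_{\tilde\beta}$ and $C^0=\Cov_{\pi_{\tilde\beta}}(H)$, and let $z=(x,t)\sim\mu_{\tilde\beta}$. We have $H(x)-\E H=\E[z-\E z\mid x]$. By Jensen's inequality and (F1),
\begin{equation}\label{eq:mom}
\|\ip{\theta}{H(x)-\E H}\|_{L^q}\lesssim q\sqrt{\theta^\top C\theta}\qquad\text{for all }\theta\text{ and }q\ge1 .
\end{equation}

\emph{Effective dimension.} We claim that
\begin{equation}\label{eq:rank}
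\tr(C^{-1}C^0)\le3d .
\end{equation}
Let $x^\circ$ minimise $F$ and put $u_i^\circ=\ip{a_i}{x^\circ}$. Choose subgradients $g_i\in\partial\phi_i(u_i^\circ)$ with $\sum_ig_ia_i=0$, and set
\[
U_i=\tilde\beta\bigl(t_i-\phi_i(u_i^\circ)-g_i\ip{a_i}{x-x^\circ}\bigr).
\]
This is an affine function of $z$, so it is log-concave, and $U_i\ge\tilde\beta s_i\ge0$. Write $\E U_i=1+b_i$. Then $b_i\ge0$, and
\[
\sum_ib_i=\tilde\beta\,\E[F(x)-F(x^\circ)]\le d
\]
by Lemma~\ref{lem:temper}. The number $1/(C^{-1})_{t_it_i}$ is the residual variance of $t_i$ after linear regression on the other coordinates of $z$. It is therefore at most $\tilde\beta^{-2}\Var U_i$, which is at most $\tilde\beta^{-2}(1+b_i)^2$ by (F1). Using \eqref{eq:C},
\[
\tr(C^{-1}C^0)=d+n-\tilde\beta^{-2}\sum_i(C^{-1})_{t_it_i}\le d+\sum_i\Bigl(1-\frac1{(1+b_i)^2}\Bigr)\le d+2\sum_ib_i\le3d .
\]

\emph{Lower bound on $\Gamma$.} Put $w_j=C^{-1/2}\Delta_j$ and $\bar D=\tilde\beta^{-2}C^{-1/2}DC^{-1/2}\preceq I$. Then $\E w_jw_j^\top+\bar D\succeq I$, and $\E|w_j|^2\le6d$ by \eqref{eq:rank}. For a unit vector $\theta$, the Cauchy--Schwarz inequality, \eqref{eq:mom} and Markov's inequality give
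\[
\E\bigl[\ip{\theta}{w_j}^2\,1\{|w_j|^2>Ld\}\bigr]\lesssim L^{-1/2}.
\]
Fix a universal $L$ for which the left side is at most $1/2$. The matrices
\[
M_j=w_jw_j^\top1\{|w_j|^2\le Ld\}+\bar D
\]
then satisfy $\E M_j\succeq I/2$ and $0\preceq M_j\preceq(Ld+1)I$. By (F4), $\Gamma\succeq C/4$ with probability at least $1-\delta/2$.

\emph{Upper bound on $G_i$.} Apply \eqref{eq:mom}, with $q$ a large multiple of $\ell$, to both coordinates of $(B_iCB_i^\top)^{-1/2}B_i\Delta_j$. With probability at least $1-\delta/2$, all these vectors have norm $\lesssim\ell$. Since also $\tilde\beta^{-2}D\preceq C$, we get $B_i\Gamma B_i^\top\lesssim\ell^2B_iCB_i^\top$ for all $i$.

\emph{Change of temperature.} By Lemma~\ref{lem:temper}, $\chi^2(\pi_\beta\|\pi_{\tilde\beta})\le1$. The Cauchy--Schwarz inequality and \eqref{eq:mom} give
\[
\Var_{\pi_\beta}\ip\theta H\le\sqrt2\,\bigl\|\ip{\theta}{H-\E_{\pi_{\tilde\beta}}H}\bigr\|_{L^4(\pi_{\tilde\beta})}^2\lesssim\theta^\top C\theta .
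\]
Hence $C_\beta\lesssim C$. Exchanging $\beta$ and $\tilde\beta$ gives $C\lesssim C_\beta$. The implied constants in these matrix inequalities do not depend on $c_2$, which completes the proof.
\end{proof}

\begin{proposition}\label{prop:gap}
If $\Gamma$ is adapted to $\beta$, then $\|P^kf\|_{L^2(\pi_\beta)}\le\delta\|f\|_{L^2(\pi_\beta)}$ for every $f$ with $\pi_\beta(f)=0$.
\end{proposition}
\begin{proof}
Change variables linearly so that $\Gamma=I$.

\emph{Smooth potentials.} Let $V$ be convex with Lipschitz gradient, and let $\mu\propto e^{-V}$ have Poincar\'e constant $A$. Norms and inner products are those of $L^2(\mu\otimes\mathcal N(0,I))$. The Hamiltonian flow acts on this space as a unitary group, with skew-adjoint generator
\[
\mathcal T=\ip{v}{\nabla_z}-\ip{\nabla V}{\nabla_v}.
\]
Let $f=f(z)$ have mean zero. Put $u=\int_0^\infty e^{-\tau}e^{\tau\mathcal T}f\,d\tau$ and $e=u-f=\mathcal Tu$. Since $\ip ue=0$,
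\begin{equation}\label{eq:pyth}
\|u\|^2=\|f\|^2-\|e\|^2 .
\end{equation}

For $g\in C_c^\infty$, set
\[
\mathcal Lg=\Delta g-\ip{\nabla V}{\nabla g},\qquad \chi=\ip v{\nabla g},\qquad \mathcal T\chi=v^\top\nabla^2g\,v-\ip{\nabla V}{\nabla g}.
\]
The average of $\mathcal T\chi$ over $v$ is $\mathcal Lg$. Therefore
$\ip e\chi=-\ip u{\mathcal T\chi}=-\ip f{\mathcal Lg}-\ip e{\mathcal T\chi}$, that is,
\begin{equation}\label{eq:test}
\ip f{-\mathcal Lg}=\ip e{\chi+\mathcal T\chi}.
\end{equation}
Integration by parts and convexity give
\[
\|\mathcal Lg\|^2=\E\|\nabla^2g\|_F^2+\E\ip{\nabla g}{\nabla^2V\nabla g}\ge\E\|\nabla^2g\|_F^2 .
\]
Hence $\|\mathcal T\chi\|^2=\|\mathcal Lg\|^2+2\E\|\nabla^2g\|_F^2\le3\|\mathcal Lg\|^2$. The Poincar\'e inequality gives $\|\chi\|^2=\E|\nabla g|^2\le A\|\mathcal Lg\|^2$. As $\chi$ is odd in $v$ and $\mathcal T\chi$ is even, \eqref{eq:test} yields
\[
\ip f{-\mathcal Lg}\le\sqrt{A+3}\,\|e\|\,\|\mathcal Lg\|.
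\]

The functions $\mathcal Lg$ are dense among the functions of mean zero in $L^2(\mu)$. Indeed, a function $\psi$ orthogonal to all of them solves $\mathcal L\psi=0$ weakly, so it lies in $H^1_{\rm loc}$. For cut-off functions $\zeta$ it then satisfies $\E|\nabla(\zeta\psi)|^2=\E\psi^2|\nabla\zeta|^2$, which forces $\psi$ to be constant. Letting $-\mathcal Lg\to f$, we get $\|f\|^2\le(A+3)\|e\|^2$. By \eqref{eq:pyth},
\begin{equation}\label{eq:gap}
\|u\|^2\le\Bigl(1-\frac1{A+3}\Bigr)\|f\|^2 .
\end{equation}

\emph{Hard walls.} Write $K$ as the intersection of the half-spaces $S_p$ belonging to its distinct facets. Let $V_0$ be the linear potential of $\mu_\beta$, and put
\[
V_\rho=V_0+\frac1{2\rho^2}\sum_p\dist(\cdot,S_p)^2 .
\]
This is convex with Lipschitz gradient. The function $V_0$ grows linearly on $K$, and $\dist(\cdot,K)$ is bounded by a constant times $\max_p\dist(\cdot,S_p)$. So $e^{-V_\rho}$ has finite moments, and it decreases to $e^{-V_0}1_K$ as $\rho\downarrow0$. The normalised measures converge to $\mu_\beta$ in total variation and in covariance. Since $C_\beta\preceq c_1I$, (F3) gives $A\lesssim\ell$ for small $\rho$.

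Consider a billiard trajectory as in (F5). Between collisions the flow of $V_\rho$ obeys the same equation as the billiard. Near a collision only one penalty term is active, once $\rho$ is small. The signed distance $s$ to that facet then solves $\ddot s=\text{const}+s_-/\rho^2$. The particle therefore leaves the wall after a time $\mathcal O(\rho)$ with its normal velocity reversed, and its tangential motion is unaffected. By induction over the collisions, the positions converge to those of the billiard at every time.

For bounded continuous $f$, Fatou's lemma now transfers \eqref{eq:gap} to the billiard, and density extends it to all $f\in L^2(\mu_\beta)$ of mean zero. If $f$ depends only on $x$, then $Pf=\E[u\mid x]$. So $\|Pf\|^2\le(1-c/\ell)\|f\|^2$ for a universal $c>0$, and the choice of $k$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:cost}
Let $\Gamma$ be adapted to $\beta$, and run Algorithm~\ref{alg:step} from $x\sim\pi_\beta$. There is an event $\mathcal G$ with $\PP(\mathcal G^c)\lesssim\delta$ on which the algorithm returns the exact endpoint of the billiard, and
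\[
\E[\text{\rm number of operations}\cdot1_{\mathcal G}]\lesssim nd\,\ell^4 .
\]
\end{proposition}
\begin{proof}
Let $(z(\tau),v(\tau))$ be the exact billiard, which is stationary and independent of $T$. Define
\[
q_i=G_i^{-1/2}B_iz,\qquad E_i'=G_i^{-1/2}E_i,\qquad d_i=\dist(q_i,\R^2\setminus E_i').
\]
At each time $\dot q_i\sim\mathcal N(0,I_2)$. Adaptedness and Lemma~\ref{lem:temper} give $\|G_i\|\le\delta^{-\mathcal O(1)}$, with an exponent that does not depend on $c_4$ or $c_5$.

\emph{Distance to contact.} We first show that
\begin{equation}\label{eq:small}
\PP(d_i<r)\lesssim\ell\,r\qquad\text{for all }r>0 .
\end{equation}
The point $q_i$ has a log-concave density $\rho$ supported in $E_i'$, with mean $\bar q$. By adaptedness its covariance is at least $\sigma^2I$, where $\sigma=(c_1\ell^2)^{-1/2}$. By the last part of (F1), every line bounding a half-plane that contains $E_i'$ is at distance at least $\sigma$ from $\bar q$. So $E_i'$ contains the disc of radius $\sigma$ about $\bar q$.

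Let $0<\theta\le1$. If $\bar q+(1+\theta)(q_i-\bar q)\in E_i'$, then $d_i\ge\theta\sigma/2$ by convexity. The probability of this event is
\[
(1+\theta)^{-2}\int_{E_i'}\rho\Bigl(\bar q+\frac{w-\bar q}{1+\theta}\Bigr)dw
\ge(1+\theta)^{-2}\int_{E_i'}\rho(w)\Bigl(\frac{\rho(\bar q)}{\rho(w)}\Bigr)^{\theta/(1+\theta)}dw\ge e^{-4\theta},
\]
by log-concavity and (F2). Taking $\theta=2r/\sigma$ proves \eqref{eq:small} for $r\le\sigma/2$. For larger $r$ it is trivial.

\emph{Collisions.} Put $\nu_i=(-\phi_i'(\ip{a_i}x),1)$ and $\omega_i=|G_i^{1/2}\nu_i|$. Given the position, $\dot s_i$ is a centred Gaussian of variance $\omega_i^2$. The slack $s_i$ has density $\beta$ at zero and is independent of $x$, of $v$ and of the other slacks. By (F5), collisions with term $i$ occur at rate $\beta\,\E\omega_i/\sqrt{2\pi}$.

The tangent line to $E_i'$ below $q_i$ is at distance $s_i/\omega_i$ from $q_i$, so $d_i\le s_i/\omega_i$. Hence $\PP(d_i<r)\ge\E[1-e^{-\beta r\omega_i}]$. Divide by $r$, let $r\to0$ and use \eqref{eq:small}. This shows that
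\begin{equation}\label{eq:rate}
\text{the rate of collisions with term $i$ is }\lesssim\ell .
\end{equation}
By the same independence, the collisions with term $i$ at which a given other slack is below $\delta^4$ occur at rate $\lesssim\ell\delta^4$.

\emph{The good event.} Put $h=r_0/(2\Lambda)$. All visits take place at multiples of $h$. Let $\mathcal G$ be the event that the trajectory is regular as in (F5) and that
\begin{enumerate}
\item[(i)] $T\le\ell$;
\item[(ii)] $\int_{jh}^{(j+1)h}|\dot q_i|\,d\tau\le\Lambda h$ for all $i$ and all integers $0\le j\le\ell/h$;
\item[(iii)] at each collision before time $\ell$, every slack other than the colliding one is at least $\delta^4$.
\end{enumerate}
Condition (i) fails with probability $\delta$. By Jensen's inequality and stationarity,
\[
\E\exp\Bigl(h^{-1}\int_{jh}^{(j+1)h}|\dot q_i|\,d\tau\Bigr)\le\E e^{|\dot q_i(0)|}\lesssim1 .
\]
So (ii) fails with probability $\lesssim n(\ell/h)e^{-\Lambda}\le\delta$. Condition (iii) fails with probability $\lesssim n^2\ell^2\delta^4\lesssim\delta$.

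\emph{Correctness on $\mathcal G$.} Suppose that the algorithm has followed the billiard up to a visit to term $i$. If $i$ is marked far with parameter $r$, then $E_i'$ contains a square of half-side $r$ about $q_i$. By (ii), $q_i$ moves by at most $r/2$ before the next visit, so the billiard has no collision with $i$ in this interval.

If $i$ is marked near, then $d_i\le\sqrt2\,r_0$ at the visit, and $q_i$ moves by at most $r_0/2$ before the next one. The norm of $G_i$ and the slopes of $\phi_i$ are at most $\delta^{-\mathcal O(1)}$. For $c_4$ large, it follows that throughout the interval $\ip{a_i}x$ moves by less than the grid spacing $\eta$, and $s_i<\delta^4$. The first fact shows that the three affine pieces give the correct collisions. The second, together with (iii), shows that at each collision the colliding term is the only near one. By induction over the events, the algorithm follows the billiard up to time $T$.

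\emph{Cost on $\mathcal G$.} Let $\bar d_i=\min\{1,\max\{d_i,r_0\}\}$. Consider an interval between successive visits to $i$, of length $r/(2\Lambda)$, with $r=r_0$ if $i$ is near. By the maximality of $r$ and (ii), we have $\bar d_i\le4r$ on this interval. So the interval contributes at least $1/(8\Lambda)$ to $\int d\tau/\bar d_i$, and the number of visits to $i$ is at most
\[
1+8\Lambda\int_0^T\frac{d\tau}{\bar d_i(\tau)} .
\]
By \eqref{eq:small},
\[
\E[1/\bar d_i]\le1+\int_{r_0}^1\PP(d_i<r)\,r^{-2}\,dr\lesssim\ell^2 .
\]
Thus the expected number of visits to $i$ on $\mathcal G$ is $\lesssim\ell^3$. The expected number of collisions with $i$ is $\lesssim\ell$, by \eqref{eq:rate}. Each visit or collision costs $\mathcal O(m+\ell)$ operations, including the work on the priority queue. Starting and finishing the step cost $\mathcal O(nm)$. Summing over $i$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
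Take $\delta$ of order $(\epsilon/(N\Theta M))^{c_6}$, with $c_6$ a large universal constant, and replace $F$ by the approximation of Lemma~\ref{lem:reduce}. Algorithm~\ref{alg:warm} has $J\lesssim\ell^2\sqrt d$ stages. We couple the computation with a \emph{reference process} whose particles have exactly the intended laws.

\emph{One move.} Let $\beta\le\beta'\le(1+\alpha)\beta$, fix $\Gamma$ adapted to $\beta'$, and apply $k$ steps at $\beta'$ to $X\sim\pi_\beta$. By Lemma~\ref{lem:temper}, removing an event of probability at most $2\delta$ leaves $X$ with a conditional law $\nu\le3\pi_{\beta'}$. By invariance, $\nu P^j\le3\pi_{\beta'}$ for all $j$. The bounds of Proposition~\ref{prop:cost} therefore hold at each step, with an extra factor $3$. By Proposition~\ref{prop:gap}, $\nu P^k$ is within $\mathcal O(\delta)$ of $\pi_{\beta'}$ in total variation.

Consequently the output can be coupled with a point $X'$ of law exactly $\pi_{\beta'}$. They agree on an event whose complement has probability $\lesssim k\delta$, and the expected cost on this event is $\Ot(nd)$. The reference process moves $X$ to $X'$, using independent randomness for different particles. If $\Gamma$ is not adapted, the reference process draws $X'\sim\pi_{\beta'}$ afresh and we record a failure. For every value of $\Gamma$, then, a reference move takes $\pi_\beta$ to $\pi_{\beta'}$.

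\emph{The warm-up.} Start the reference particles independently from $\pi_{\beta_0}$. By Lemma~\ref{lem:reduce}, each agrees with its actual counterpart with probability $1-\mathcal O(\delta)$.

Suppose that at the beginning of stage $j$ the reference particles are independent with law $\pi_{\beta_j}$. Conditionally on $\mathcal B$, the moved particles of $\mathcal A$ and the moved passive particles are independent with law $\pi_{\beta_{j+1}}$. They are therefore also independent of $\mathcal B$. The same argument, conditionally on these particles, applies to the move of $\mathcal B$. So the inductive hypothesis holds at stage $j+1$. By Proposition~\ref{prop:ens}, each preconditioner is adapted with probability at least $1-\delta$.

Let $\mathcal F$ be generated by the entire history of $\mathcal A$ and $\mathcal B$ in the reference process. This history does not depend on the passive particles. Given $\mathcal F$, the passive particles evolve independently, and each has law $\pi_{\beta_j}$ at the beginning of stage $j$.

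The two groups make $4mJ$ moves and build $2J$ preconditioners, at a total cost of $\Ot(nd^{5/2})$. Each passive particle costs $\Ot(nd^{3/2})$. Here and below, costs are expectations restricted to the event that no failure occurs.

\emph{Part (b).} Use $M$ passive particles. Their reference law at the end is $\pi_1^{\otimes M}$, which is within $\mathcal O(M\delta)$ of $\pi_*^{\otimes M}$.

\emph{Part (a).} Use one passive particle. After the warm-up, build $\Gamma$ from $\mathcal B$, run the chain at $\beta=1$, and record every $k$-th state. The reference process uses the exact kernel $P$ if $\Gamma$ is adapted, and independent samples from $\pi_1$ otherwise. Given $\mathcal F$, it is stationary with law $\pi_1$, and Proposition~\ref{prop:gap} gives \eqref{eq:corr} for $\pi_1$ with $\delta$ in place of $\epsilon$. The conditional means do not depend on $\mathcal F$, so the same bound holds unconditionally. By Proposition~\ref{prop:cost}, each recorded state costs $\Ot(nd)$.

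To change the marginals, apply independently to each reference state a Markov kernel $Q$ that realises a maximal coupling of $\pi_1$ with $\pi_*$. Each state is changed with probability $\mathcal O(\delta)$. The bound \eqref{eq:corr} is preserved, because $\Var_{\pi_1}(Qf)\le\Var_{\pi_*}f$.

\emph{Part (c).} Use $J$ passive particles, one for each stage. At the beginning of stage $j$, run the $j$-th of them at parameter $\beta_j$ as in part (a), recording $M_0$ states. Let $W_j$ be the average of $e^{-(\beta_{j+1}-\beta_j)F}$ over these states.

In the reference process, given $\mathcal F$, the $W_j$ are independent with means $Z(\beta_{j+1})/Z(\beta_j)$. A single term of $W_j$ has relative variance $\chi^2(\pi_{\beta_{j+1}}\|\pi_{\beta_j})\le1$. By the correlation bound, $W_j$ has relative variance at most $2/M_0$. So $\prod_jW_j$ has mean $Z(1)/Z(\beta_0)$ and relative variance at most $(1+2/M_0)^J-1$.

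Take $M_0$ to be a large constant times $J/\epsilon^2$. By Chebyshev's inequality, the relative error is at most $\epsilon/2$ with probability at least $9/10$. Lemma~\ref{lem:reduce} gives $Z(\beta_0)$ explicitly and compares $Z(1)$ with the original integral, both up to factors $1+\mathcal O(\delta)$. The additional cost is $\Ot(Jnd^{3/2}+JM_0nd)=\Ot(nd^2/\epsilon^2)$.

\emph{Running time.} In each case the total number of steps is polynomial in $d$, $M$, $1/\epsilon$ and $\ell$. For $c_6$ large, the probability of any failure is therefore at most $\epsilon_1^2$, where $\epsilon_1=\epsilon/20$. Let $\bar Q$ be the bound obtained above for the expected cost in the absence of failures. Stop the computation, with an arbitrary output, if it uses more than $\bar Q/\epsilon_1$ operations. By Markov's inequality this adds at most $\epsilon_1$ to the probability of error. The expected cost is now at most $\bar Q+\epsilon_1^2\bar Q/\epsilon_1\le2\bar Q$. Since $n\le2N$, the theorem follows.
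\end{proof}

\begin{lemma}\label{lem:reduce}
Let $F$ satisfy Assumption~\ref{ass}, and put $\eta=\delta^2$, $R=\delta^{-4}$ and $\beta_0=\delta^8$. Let $\hat\phi_i$ be the linear interpolant of $\phi_i$ on $\eta\mathbb Z\cap[-\delta^{-5},\delta^{-5}]$, continued linearly outside this interval. Define
\[
\hat F=F_1+\beta_0^{-1}F_0,\qquad F_1(x)=\sum_{i=1}^N\hat\phi_i(\ip{a_i}x),\qquad F_0(x)=\sum_{j=1}^d(|x_j|-R)_+ .
\]
Then the following hold.
\begin{enumerate}
\item[(i)] $\int e^{-\hat F}=(1+\mathcal O(\delta))\int e^{-F}$, and the two normalised measures are within $\mathcal O(\delta)$ in total variation.
\item[(ii)] $\int e^{-\beta_0\hat F}=(1+\mathcal O(\delta))\,e^{-\beta_0F(0)}(2R+2)^d$, and the normalisation of $e^{-\beta_0\hat F}$ is within $\mathcal O(\delta)$ in total variation of the product distribution proportional to $e^{-F_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $\hat\phi_i$ is convex and $\Theta$-Lipschitz, so both $F$ and $F_1$ are $\delta^{-1}$-Lipschitz. The Lipschitz bound and Assumption~\ref{ass} give
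\[
\frac{\int_{|x|>R}e^{-F}}{\int e^{-F}}\le\frac{e^{\Theta-R/(2\Theta)}\int e^{-|x|/(2\Theta)}}{\int e^{-|x|/\delta}}=e^{\Theta-R/(2\Theta)}(2\Theta/\delta)^d\le\delta .
\]
On the cube $[-R,R]^d$ we have $|\ip{a_i}x|\le\delta^{-5}$, and hence $F\le\hat F\le F+N\Theta\eta\le F+\delta$. For $x$ outside the cube, let $\bar x$ be its projection onto the cube. Then
\[
F_1(x)\ge F(x)-2|x-\bar x|/\delta,\qquad F_0(x)\ge|x-\bar x| ,
\]
so $\hat F\ge F$ there as well. This proves (i).

For (ii), note that $\int e^{-F_0}=(2R+2)^d$ and $\beta_0|F_1(x)-F(0)|\le\delta^7|x|_1$. Under the product distribution, $\E e^{\delta^7|x|_1}=1+\mathcal O(\delta^7dR)=1+\mathcal O(\delta)$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:temper}
Let $F$ be the function $\hat F$ of Lemma~\ref{lem:reduce}, let $\beta_0\le\beta\le1$, and let $\beta\le\beta'\le(1+\alpha)\beta$. Then:
\begin{enumerate}
\item[(i)] $\E_{\pi_\beta}[\beta(F-\min F)]\le d$, $\Var_{\pi_\beta}(\beta F)\le d$ and $\|C_\beta\|\le\delta^{-\mathcal O(1)}$;
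\item[(ii)] $\chi^2(\pi_\beta\|\pi_{\beta'})\le1$, $\chi^2(\pi_{\beta'}\|\pi_\beta)\le1$ and $\pi_\beta(d\pi_\beta/d\pi_{\beta'}>e)\le2\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x^\circ$ minimise $F$. Convexity and integration by parts give
\[
\E[\beta(F(x)-F(x^\circ))]\le\E\ip{\beta\nabla F(x)}{x-x^\circ}=d .
\]
The function $(y,b)\mapsto bF(y/b)$ is jointly convex for $b>0$. By (F1), $b^dZ(b)=\int e^{-bF(y/b)}dy$ is log-concave in $b$. With $\psi=\log Z$, this says that
\[
\Var_{\pi_b}F=\psi''(b)\le d/b^2 .
\]
From the definition of $\hat F$ we have $F(x)-F(0)\ge\beta_0^{-1}(|x|_1/2-dR)$. Hence $|x|_1\le2dR+2\beta(F(x)-\min F)$, and $\E|x|^2\le\delta^{-\mathcal O(1)}$. The Lipschitz constant of $H$ and $\beta^{-1}$ are also at most $\delta^{-\mathcal O(1)}$, so \eqref{eq:C} proves (i).

For (ii), put $\gamma=\beta'-\beta$ and let $1\le q\le\ell$. Then $q\gamma\le\beta/4$, and $\psi''\le2d/\beta^2$ on $[3\beta/4,\infty)$. By Taylor's theorem,
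\[
\log\E_{\pi_\beta}\Bigl(\frac{d\pi_\beta}{d\pi_{\beta'}}\Bigr)^q=\psi(\beta-q\gamma)+q\psi(\beta+\gamma)-(q+1)\psi(\beta)\le(q^2+q)\alpha^2d\le\frac18 .
\]
The case $q=1$ gives the first bound. The case $q=\ell$ and Markov's inequality give the third. Finally,
\[
\log\bigl(1+\chi^2(\pi_{\beta'}\|\pi_\beta)\bigr)=\psi(\beta+2\gamma)-2\psi(\beta+\gamma)+\psi(\beta)\le\alpha^2d\le\frac1{16},
\]
which gives the second.
\end{proof}

\end{document}
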